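\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A sublinear bound for Chabauty--Coleman sets}
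\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two independent abelian integrals on a curve of genus $g$ over $\Q_p$ with good reduction have $O_g(p^{2/3})$ common zeros over $\Q_p$. The same method gives an elliptic analogue of the Heath-Brown--Konyagin energy bound, and a power saving for the number of pairs of canonical lifts on a non-modular plane curve modulo $p^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq 2$ over $\Q_p$ with good reduction, where $p>2g$, and let $O\in X(\Q_p)$. A non-zero subspace $V\subset H^0(X,\Omega^1)$ defines the {\it Chabauty--Coleman set}
$$Z(V)=\Big\{P\in X(\Q_p)\ ;\ \int_O^P\omega=0\ \text{ for all }\omega\in V\Big\}.$$
If $X$ and $O$ are defined over $\Q$ and the Jacobian has Mordell--Weil rank $r<g$, then $X(\Q)\subset Z(V)$ for some $V$ of dimension $g-r$. Coleman \cite{coleman} proved that
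$$\#Z(V)\leq \#X(\F_p)+2g-2.$$
Stoll \cite{stoll} used the whole of $V$ to reduce the term $2g-2$, and bounds without the good reduction hypothesis are given in \cite{krzb}. All these bounds grow at least linearly with $p$.

For $\dim V=1$ linear growth is the truth; see Remark \ref{one}. For $\dim V\geq 2$ the equations are overdetermined, and their solutions are expected to be exceptional, and in particular algebraic when $V$ comes from a Mordell--Weil group; cf.\ the remark after Question 2.1 in \cite{problems}. A basic quantitative question is then whether most residue discs are free of solutions. We know of no earlier bound of the form $\#Z(V)=o(p)$ for general $V$. The difficulty is that the usual argument treats each disc separately, and any one disc can contain a solution. We answer the question as follows.

\begin{theorem}\label{main}
If $\dim V=n\geq 2$ then
$$\#Z(V)\leq c(g)\,p^{\,n/(2n-1)}\leq c(g)\,p^{2/3},$$
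where $c(g)$ depends only on $g$.
\end{theorem}

Only congruences modulo $p^2$ are used; the precise statement is Theorem \ref{sieve}. We prove two further results of the same kind. Theorem \ref{ell} bounds by $O(p^{5/2})$ the additive energy of the abscissae of the prime-to-$p$ torsion points of an elliptic curve over $\Z/p^2\Z$. For the multiplicative group this is a theorem of Heath-Brown and Konyagin \cite{hbk}. Theorem \ref{mod} says that a non-modular plane curve of bounded degree contains, modulo $p^2$, only $O(p^{5/6})$ pairs of $j$-invariants of canonical lifts of elliptic curves over $\F_p$. The trivial bounds in these two problems are $O(p^3)$ and $O(p)$.

The study of unlikely intersections modulo $p^2$ goes back to Raynaud \cite{raynaud} and Buium \cite{pjets}, and was recently extended by Dogra and Pandit \cite{dp}. These papers deal with points over $\overline{\F}_p$, and the bounds obtained there exceed $p$. To count points over $\F_p$ we use Stepanov's method, in the form developed by Mit'kin \cite{mitkin} and Heath-Brown \cite{hb} for the truncated logarithm; see \cite{gw} for other truncated series. That method needs a function of degree $O(p)$ which satisfies a differential equation of bounded complexity. We find such functions on the first arithmetic jet space, using the divided Frobenius pull-back of differential forms from \cite{bb}.

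The paper is organized as follows. Section 2 contains a counting theorem for solutions of differential systems on curves over $\F_p$. In section 3 we recall the first jet space and represent characters of abelian schemes modulo $p^2$ by rational functions on it. Sections 4, 5 and 6 treat, in turn, curves of higher genus, elliptic curves, and the modular curve.

\begin{remark}
Theorem \ref{main} falls short of the full expectation above: we prove neither that the points of $Z(V)$ are algebraic nor that their number is bounded independently of $p$. On the other hand it is not a consequence of uniform bounds in the Mordell--Lang conjecture. Those concern subgroups of finite rank, whereas for $n<g$ the subgroup of the Jacobian cut out by $V$ is a $p$-adic Lie group of positive dimension.
\end{remark}

\section{Stepanov's method for differential systems}

{\it Throughout the paper $p\geq 5$ is a prime and $k=\F_p$. Unless called plane, curves are smooth and projective, with connected geometric fibers.}

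For a non-zero vector $a=(a_i)$ of rational functions on a curve over a field we set
$$h(a)=-\sum_P \deg P\cdot \min_i v_P(a_i),$$
the sum being over the closed points. The degree of a function $f$ is $h(1,f)$. The height $h(W)$ of a space $W$ of such vectors is the height of its Pl\"ucker vector. Heights are unchanged by extension of the constants. We denote by $\cC$ the Cartier operator on rational $1$-forms of a curve over a perfect field. It is additive, its kernel consists of the exact forms, and $\cC(u^pt^{p-1}dt)=u\,dt$.

Let $Y$ be a curve over $k$ with function field $L$, let $t\in L$ be separating, and put $\partial=d/dt$. Let $K=L^p$, and let $M\supset K\otimes_kL$ be the function field of the curve $Y_K$ over $K$. For $u\in L$ we write $\underline u=u^p\otimes 1$, which is a {\it constant} of $M$, and we identify $v\in L$ with $1\otimes v$. The multiplication map
$$K\otimes_k L\to L,\qquad \underline u\,v\mapsto u^pv,$$
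is evaluation at a closed point $\xi$ of $Y_K$. This point has degree $[L:L^p]=p$ and lies above the generic point of $Y$. We extend $\partial$ to $M$ by $K$-linearity. It preserves the local ring $\cO_\xi$ and commutes with evaluation at $\xi$.

\begin{definition}
A {\it system} on $(Y,t)$ is a square matrix $\cA=(\cA_{ij})_{0\leq i,j\leq m}$ over $K\otimes_kL$, together with a non-zero vector $s\in L^{m+1}$ such that
\begin{equation}\label{system}
\partial s=\cA(\xi)s+\gamma s
\end{equation}
for some $\gamma\in L$. It has {\it complexity at most $d$} if $m$, $\deg t$ and the genus of $Y$ are at most $d$, if $h(s)\leq dp$, and if each $\cA_{ij}$ is a sum of at most $d$ terms $\underline u\,v$ with $\deg u,\deg v\leq d$.
\end{definition}

Let $T=(T_0,\dots,T_m)$ be variables and let $M[T]_C$ be the space of forms of degree $C$, with its monomial basis. It is preserved by the derivation
$$\cD=\partial+\sum_{i,j}\cA_{ij}T_j\frac{\partial}{\partial T_i}.$$
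For $Q\in\cO_\xi[T]_C$ let $Q(s)\in L$ be obtained by evaluating the coefficients at $\xi$ and substituting $s$ for $T$. By (\ref{system}),
\begin{equation}\label{chain}
\partial\big(Q(s)\big)=(\cD Q)(s)+C\gamma\,Q(s).
\end{equation}

\begin{definition}
Let $0<\epsilon<1$. The system is {\it $\epsilon$-free} if, for $1\leq C<p$, every non-zero $\cD$-stable $M$-subspace $W\subset M[T]_C$ with $h(W)\leq\epsilon p$ contains an element $Q\in\cO_\xi[T]$ with $Q(s)\neq 0$.
\end{definition}

The vector $s$ defines a morphism $Y\to\mathbb P^m$, whose value at $P$ we denote by $s(P)$.

\begin{theorem}\label{stepanov}
Consider an $\epsilon$-free system of complexity at most $d$. Let $1\leq e\leq m$ and let $U\subset k^e$ be non-empty. Let $Z$ be the set of $P\in Y(k)$ such that, for some $c\in U$, the point $s(P)$ satisfies $T_j=c_jT_0$ for $j=1,\dots,e$. If $C_0\geq 1$ is a real number with $C_0^{2m}\leq p$ and $C_0^{m+e+1}\leq p\,\#U$, then
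$$\#Z\ll_{d,\epsilon}\ p\,\#U/C_0^{e}.$$
\end{theorem}

\begin{proof}
Let $\Sigma$ consist of the poles of $t$, the zeros of $dt$, and the poles of the functions $u,v$ occurring in $\cA$. Let $\Delta$ be a multiple of $\sum_{P\in\Sigma}P$ and put $\cL_n=H^0(Y,\cO(n\Delta))$. We can choose $\Delta$, of degree $O_d(1)$, so that all $u,v$ lie in $\cL_1$, and so that $\partial\cL_n\subset\cL_{n+1}$ and $\dim\cL_n\geq n$ for all $n\geq 0$.

Let $\kappa>0$ be small in terms of $d$ and $\epsilon$, and set
$$C=\lfloor\kappa C_0\rfloor,\qquad D=\lfloor\kappa C^{e+1}/\#U\rfloor.$$
If $C=0$ or $D<C$ then $C_0^e\ll\#U$, and the theorem follows from $\#Y(k)\ll p$. So we may assume $1\leq C\leq D$. Note that $D<p$.

Consider the $k$-vector space $\underline{\cL_C}\otimes\cL_D\otimes k[T]_C$, whose dimension is at least $C^{m+1}D/m!$. For $Q$ in this space,
\begin{equation}\label{growth}
\cD^iQ\in\underline{\cL_{C+i}}\otimes\cL_{D+i}\otimes k[T]_C.
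\end{equation}
Let $\nu:K\otimes_kL\to L$ be the $k$-linear map $\underline u\,v\mapsto uv$. We require that, for all $i<D$ and $c\in U$, the form $\nu(\cD^iQ)\in\cL_{4D}\otimes k[T]_C$ become zero under the substitution $T_j=c_jT_0$, $1\leq j\leq e$. The number of linear conditions is
$$O_d(\#U\cdot D^2C^{m-e})=O_d(\kappa C^{m+1}D).$$
So there is a solution $Q\neq 0$, which we fix.

\medskip

{\it Claim 1. $Q(s)\neq 0$.}

\medskip

We argue as in Shidlovskii's lemma. Let $\rho$ be maximal such that $Q,\dots,\cD^{\rho-1}Q$ are linearly independent over $M$. Their span $W$ is $\cD$-stable, and $\rho\leq(2C)^m$. By (\ref{growth}) the coordinates of $Q\wedge\dots\wedge\cD^{\rho-1}Q$ are sections of $\cO(n\Delta)$ on $Y_K$, where $n=\rho D+\rho^2=O_d(\kappa p)$. We may assume $n\deg\Delta\leq\epsilon p$, so that $h(W)\leq\epsilon p$. Since $\deg\xi=p$, a non-zero coordinate cannot vanish at $\xi$. Therefore $Q,\dots,\cD^{\rho-1}Q$ is an $\cO_\xi$-basis of $W\cap\cO_\xi[T]$. If $Q(s)$ were zero, all $(\cD^iQ)(s)$ would be zero by (\ref{chain}), contradicting freeness.

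\medskip

For each closed point $P$ of $Y$ let $s_P$ be an $L^\times$-multiple of $s$ which is regular and non-zero at $P$.

\medskip

{\it Claim 2. If $P\in Z\setminus\Sigma$ then $v_P(Q(s_P))\geq D$.}

\medskip

The vector $s_P$ satisfies (\ref{system}) with some $\gamma_P$ in place of $\gamma$. Looking at a coordinate which is a unit at $P$, we see that $\gamma_P$ is regular at $P$. Put $f_i=(\cD^iQ)(s_P)$. Since $P$ is rational we have $u(P)^p=u(P)$ for all $u$ regular at $P$. Hence $f_i(P)$ is the value of $\nu(\cD^iQ)$ at $(P,s_P(P))$, which is zero for $i<D$. The relations $\partial f_i=f_{i+1}+C\gamma_Pf_i$ now give $(\partial^if_0)(P)=0$ for $i<D$. As $t-t(P)$ is a uniformizer and $D<p$, the claim follows.

\medskip

At every closed point, $v_P(Q(s_P))\geq-(pC+D)v_P(\Delta)$. By Claim 1 and the product formula, $\sum_P\deg P\cdot v_P(Q(s_P))=Ch(s)$. Claim 2 then gives
$$D\cdot\#(Z\setminus\Sigma)\leq Ch(s)+(pC+D)\deg\Delta\ll pC,$$
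which proves the theorem.
\end{proof}

Our first use of Theorem \ref{stepanov} is for primitives of differential forms.

\begin{corollary}\label{prim}
Let $Y$ have genus at most $d$ and let $1\leq m\leq n\leq d$. Let $\eta_1,\dots,\eta_n$ be rational $1$-forms on $Y$, with polar divisors of degree at most $d$, such that $\cC\eta_1,\dots,\cC\eta_n$ are linearly independent over $k$. Let $(u_{il})$ be an $m\times n$ matrix of rank $m$ over $L$, with entries of degree at most $d$. Assume $F_1,\dots,F_m\in L$ have degree at most $dp$ and
$$dF_i=\sum_l u_{il}^p\,\eta_l.$$

1) The $F_i$ have $O_d(p^{(m+1)/(2m+1)})$ common zeros in $Y(k)$.

2) If $m=1$ and $U\subset k$, then $\#\{P\in Y(k);\ F_1(P)\in U\}\ll_d(p\,\#U)^{2/3}$.
\end{corollary}

\begin{proof}
We may assume that $Y(k)\neq\emptyset$ and $p>d+1$. Then $L$ contains a separating $t$ of degree at most $d+1$. Put $a_i=\sum_l\underline{u_{il}}\,\eta_l/dt$. The vector $s=(1,F_1,\dots,F_m)$ and the rules $\cD T_0=0$, $\cD T_i=a_iT_0$ define a system of complexity $O_d(1)$.

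No non-trivial $K$-linear combination of the $a_i$ lies in $\partial M$. Indeed such a combination, multiplied by $dt$, is $\sum b_l\eta_l$ with $b_l\in K$ not all zero. On $Y_{\overline K}$ its Cartier image is $\sum b_l^{1/p}\cC\eta_l\neq 0$.

We deduce that the system is $\frac12$-free, by the classical argument of Ostrowski. Set $T_0=1$ and order the monomials first by degree and then lexicographically. Let $W\neq 0$ be a stable space of polynomials of degree at most $C<p$, with $h(W)\leq p/2$. Let $Q=\sum q_\beta T^\beta\in W$ be the monic element with the smallest leading monomial, say $T^\alpha$. It is a row of the reduced echelon form of $W$. So the $q_\beta$ are, up to sign, ratios of Pl\"ucker coordinates, and they have degree less than $p$. By minimality, $\cD Q=0$.

For $|\beta|=|\alpha|$ this gives $\partial q_\beta=0$. Such a $q_\beta$ is a $p$-th power on $Y_{\overline K}$ of degree less than $p$, hence lies in $K$. Suppose $\alpha_j>0$ for some $j$, and put $\beta=\alpha-e_j$, where $e_1,\dots,e_m$ is the standard basis. The coefficient of $T^\beta$ in $\cD Q$ is
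$$\partial q_\beta+\sum_i(\beta_i+1)\,q_{\beta+e_i}\,a_i=0.$$
Here $a_j$ has coefficient $\alpha_j\neq 0$ in $k$, which is impossible by the previous paragraph. So $Q=1$, and freeness follows.

Now apply Theorem \ref{stepanov} with $e=m$. For assertion 1) take $U=\{0\}$ and $C_0=p^{1/(2m+1)}$. For assertion 2) take $C_0=(p\,\#U)^{1/3}$ if $1\leq\#U\leq\sqrt p$; in the remaining cases the assertion is trivial.
\end{proof}

\section{Arithmetic jet spaces and characters modulo $p^2$}

We first recall what we need from \cite{char,pjets}. Let $X$ be a smooth scheme over $\Z_p$ with special fiber $X_0$, and let $\pi:X_1\to X_0$ be the special fiber of its first $p$-jet space. The construction is functorial and commutes with products, and
$$X_1(k)=X(\Z/p^2\Z),\qquad X_1(\overline k)=X(W_2(\overline k)).$$
Let $\delta:W_2(\overline k)\to\overline k$ be the map $\delta a=(\phi(a)-a^p)/p$, where $\phi$ is the Frobenius automorphism. A local function $f$ on $X$ gives a local function $\delta f$ on $X_1$, whose value at $P$ is $\delta(f(P))$. Above an open set with \'etale coordinates $t_i$, the map $\pi$ is a trivial affine bundle with fiber coordinates $\delta t_i$.

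Moving a point of $X(W_2(\overline k))$ by $p$ times a tangent vector $v$ changes $f$ by $p\,df(v)$. Since $\delta(a+pb)=\delta a+b^p$, it changes $\delta f$ by $df(v)^p$. In particular
\begin{equation}\label{linear}
\delta f-\sum_i(\partial f/\partial t_i)^p\,\delta t_i\quad\text{is a function on $X_0$.}
\end{equation}

The pull-back of a $1$-form $\omega$ by the universal Frobenius lift on the jet space is divisible by $p$; see \cite[\S5]{bb}. Dividing by $p$ and reducing, one gets a regular $1$-form $\omega^{(1)}$ on $X_1$. It depends only on the reduction of $\omega$, and is given locally by
\begin{equation}\label{divided}
(w\,dt)^{(1)}=w^p\big(t^{p-1}dt+d(\delta t)\big).
\end{equation}

Now let $A$ be an abelian scheme over $\Z_p$. Then $A_1$ is a connected commutative algebraic group over $k$, and $\cN=\ker\pi$ is a vector group. Its points are obtained by moving the origin by $p$ times a tangent vector $v$. An invariant form $\omega$ on $A_0$ defines a homomorphism $\ell_\omega:\cN\to\mathbb G_a$ over $k$, with value $\omega(v)^p$ at such a point. This identifies $H^0(A_0,\Omega^1)$ with $\Hom(\cN(k),k)$. If locally $\omega=\sum w_i\,dt_i$, then by the invariance of $\omega$ the function $\lambda=\sum w_i^p\,\delta t_i$ satisfies
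\begin{equation}\label{equi}
\lambda(z+n)=\lambda(z)+\ell_\omega(n),\qquad n\in\cN.
\end{equation}

A character of $A(\Z/p^2\Z)$ need not come from a homomorphism $A_1\to\mathbb G_a$. On a curve it is nevertheless given by a rational function with a simple differential.

\begin{proposition}\label{char}
Let $X$ be a curve over $\Z_p$ and $\iota:X\to A$ a morphism. Let $\chi:A(\Z/p^2\Z)\to k$ be a homomorphism whose restriction to $\cN(k)$ is $\ell_\omega$, with $\omega\neq 0$. Let $\Theta$ be an effective divisor on $X_0$ with $H^1(X_0,\cO(\Theta))=0$. Then there are a rational function $\Psi$ on $X_1$ and a rational $1$-form $\eta$ on $X_0$ with the following properties.

1) The poles of $\Psi$ are bounded by $p\,\pi^*\Theta$, and $\Psi(P)=\chi(\iota P)$ for all $P\in X(\Z/p^2\Z)$ not above $\Theta$.

2) If $t$ is a local \'etale coordinate on $X$ and $\iota^*\omega=w\,dt$, then $\Psi-w^p\,\delta t\in k(X_0)$.

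3) We have $d\Psi=(\iota^*\omega)^{(1)}-\eta$. The poles of $\eta$ are bounded by $2\Theta$, and $\cC\eta=\iota^*\omega$.
\end{proposition}

\begin{proof}
We write $\wp=\Fr-1$ for the Lang isogeny of $A_1$, of $A_0$ or of $\cN$. It is a finite \'etale Galois cover whose group is the group of $k$-points \cite[Ch.~VI]{serre}.

Let $\mathcal T$ be the sheaf on $A_0$ whose sections over $U$ are the regular functions on $\pi^{-1}U$ satisfying (\ref{equi}). It is a torsor under $\cO_{A_0}$. The group $\Gamma=\ker\chi$ acts on $(A_0,\mathcal T)$ by translations, and $\Gamma\cap\cN(k)$ acts trivially by (\ref{equi}). As $\omega\neq 0$ we have $A_1(k)=\Gamma+\cN(k)$, so $\Gamma/(\Gamma\cap\cN(k))=A_0(k)$. Thus $\mathcal T$ descends along $\wp:A_0\to A_0$, and the descended torsor is trivial on affine open sets.

Hence for each affine open $U\subset A_0$ there is a $\Gamma$-invariant $\lambda_U\in\mathcal T(\wp^{-1}U)$. It satisfies
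$$\lambda_U(z+a)=\lambda_U(z)+\chi(a),\qquad a\in A_1(k).$$
So $\lambda_U^p-\lambda_U=\Psi_U\circ\wp$ for a regular function $\Psi_U$ on $\pi^{-1}U$. If $P=\wp z$ is a $k$-point of $\pi^{-1}U$, then
$$\Psi_U(P)=\lambda_U(\Fr z)-\lambda_U(z)=\chi(P).$$
Since $\ell_\omega^p-\ell_\omega=\ell_\omega\circ\wp$ and $\wp$ is surjective on $\cN$, we also have $\Psi_U\in\mathcal T(U)$. Finally $\lambda_U-\lambda_{U'}$ is invariant under $\cN$ and $A_1(k)$. It therefore equals $c_{UU'}\circ\wp\circ\pi$ for a cocycle $c_{UU'}\in\cO(U\cap U')$, and
$$\Psi_U-\Psi_{U'}=c_{UU'}^p-c_{UU'}.$$

By the hypothesis on $\Theta$ we can write $\iota^*c_{UU'}=b_U-b_{U'}$, with $b_U$ a section of $\cO(\Theta)$ over $\iota^{-1}U$. The functions
\begin{equation}\label{glue}
\iota^*\Psi_U-b_U^p+b_U
\end{equation}
glue to a rational function $\Psi$. Assertion 1) holds because $b_U^p-b_U$ vanishes at the rational points outside $\Theta$. Locally $\Psi_U$ differs from $\sum w_i^p\,\delta t_i$ by a function on $A_0$, so assertion 2) follows from (\ref{linear}).

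Write $\Psi=w^p\,\delta t+\rho$. By (\ref{divided}),
$$\eta:=(\iota^*\omega)^{(1)}-d\Psi=w^pt^{p-1}dt-d\rho$$
is a form on $X_0$, and $\cC\eta=w\,dt$. By (\ref{glue}) and the regularity of $(\iota^*\omega)^{(1)}$, the form $\eta+db_U$ is regular on $\iota^{-1}U$. This proves assertion 3).
\end{proof}

\section{Curves of higher genus}

In this section $X$ is a curve of genus $g\geq 2$ over $\Z_p$ and $J$ is its Jacobian.

\begin{theorem}\label{sieve}
Let $2\leq n\leq g$ and let $\Gamma\subset J(\Z/p^2\Z)$ be a subgroup of index divisible by $p^n$. Let $S\subset X(\Z/p^2\Z)$ be such that $[P-P']\in\Gamma$ for all $P,P'\in S$. Then the image of $S$ in $X(k)$ has $O_g(p^{n/(2n-1)})$ elements.
\end{theorem}

\begin{proof}
We may assume $S\neq\emptyset$. Lift a point of $S$ to $O\in X(\Z_p)$ and let $\iota:X\to J$ be the embedding based at $O$, so that $\iota(S)\subset\Gamma$. Let $\Gamma_0$ be the image of $\Gamma$ in $J(k)$.

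Assume first that $p$ divides $[J(k):\Gamma_0]$. For a non-trivial complex character $\psi$ of $J(k)$, Weil's theorem on unramified $L$-functions \cite{weil} gives
$$\Big|\sum_{P\in X(k)}\psi(\iota P)\Big|\leq(2g-2)\sqrt p.$$
Averaging over the characters of $J(k)/\Gamma_0$, we see that at most $\#X(k)/p+(2g-2)\sqrt p$ points of $X(k)$ map to $\Gamma_0$. This is enough.

Assume now that $p$ does not divide $[J(k):\Gamma_0]$. Then the Sylow $p$-subgroup of $J(\Z/p^2\Z)/\Gamma$ is the image of $\cN(k)$. It is a $k$-vector space of dimension at least $n$. So there are homomorphisms $\chi_1,\dots,\chi_n:J(\Z/p^2\Z)\to k$ which vanish on $\Gamma$ and are linearly independent on $\cN(k)$. The corresponding invariant forms pull back to linearly independent regular forms $\omega_1,\dots,\omega_n$ on $X_0$.

Let $\Psi_i,\eta_i$ be given by Proposition \ref{char}, with $\Theta$ equal to $2g-1$ times the reduction of $O$. For $i<n$ put
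$$u_i=\omega_i/\omega_n,\qquad F_i=\Psi_i-u_i^p\,\Psi_n.$$
We have $\deg u_i\leq 2g-2$. By assertion 2) of the proposition the fiber coordinate cancels, so $F_i\in k(X_0)$. By assertion 1), $\deg F_i\leq(4g-3)p$, and $F_i$ vanishes on the image of $S$ away from $\Theta$ and the zeros of $\omega_n$. By (\ref{divided}) we have $\omega_i^{(1)}=u_i^p\,\omega_n^{(1)}$, so assertion 3) gives
$$dF_i=-\eta_i+u_i^p\,\eta_n.$$
The forms $\cC\eta_i=\omega_i$ are linearly independent. We conclude by assertion 1) of Corollary \ref{prim}, with $m=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Integration defines a continuous open homomorphism $J(\Z_p)\to V^*$. Its image $\Lambda$ is a free $\Z_p$-module of rank $n$. As $p$ is odd, the kernel of $J(\Z_p)\to J(\Z/p^2\Z)$ is $p$ times the kernel of $J(\Z_p)\to J(k)$. We thus get a surjection $J(\Z/p^2\Z)\to\Lambda/p\Lambda$. Theorem \ref{sieve}, applied to its kernel, shows that $Z(V)$ meets $O_g(p^{n/(2n-1)})$ residue discs.

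Choose an integral $\omega\in V$ with non-zero reduction $\overline\omega$. Since $p>2g$, the integral of $\omega$ has at most $1+v_P(\overline\omega)$ zeros over $\Q_p$ in the disc above $P\in X(k)$; see \cite{coleman} or \cite[\S5]{mp}. Hence $\#Z(V)$ exceeds the number of discs that it meets by at most $2g-2$.
\end{proof}

\begin{remark}\label{one}
The hypothesis $n\geq 2$ is necessary for a sublinear bound. Let $V=\Q_p\omega$ with $\omega$ as above, and assume $p\nmid\#J(k)$. Then the integral of $\omega$ takes its values in $p\Z_p$, and it maps each residue disc on which $\overline\omega$ does not vanish onto $p\Z_p$. So $\#Z(V)\geq\#X(k)-(2g-2)$.
\end{remark}

\section{Elliptic curves}

Let $E:y^2=f(x)=x^3+ax+b$ be an elliptic curve over $\Z_p$, and let $H\subset E(\Z/p^2\Z)$ be the subgroup of points of order prime to $p$. Put
$$\cX=\{x(P);\ P\in H,\ 2P\neq 0\}\subset\Z/p^2\Z,\qquad r(h)=\#\{x\in\cX;\ x+h\in\cX\}.$$
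Reduction modulo $p$ is injective on $H$, hence on $\cX$. If $p$ divides $\#E(k)$ then $\#H\leq 2$ by Hasse's bound, and $\cX$ is empty. We assume from now on that $p\nmid\#E(k)$, so that $\#\cX=p/2+O(\sqrt p)$. A point $P\in E(\Z_p)$ then reduces into $H$ exactly when $\#E(k)\cdot P\equiv 0$ modulo $p^2$. This is the elliptic Wieferich condition; cf.\ \cite{voloch}.

\begin{theorem}\label{ell}
The following bounds hold with absolute implied constants.

1) $r(h)\ll p^{2/3}$ for all $h\neq 0$ in $\Z/p^2\Z$.

2) The equation $x_1+x_2=x_3+x_4$ has $O(p^{5/2})$ solutions in $\cX$.
\end{theorem}

\begin{proof}
We have $E(\Z/p^2\Z)=H\times\cN(k)$. Let $\chi$ be the character which is zero on $H$ and equals $\ell_\omega$ on $\cN(k)$, where $\omega=dx/y$. Apply Proposition \ref{char} with $X=A=E$ and with $\Theta$ the origin. Then
$$R=\delta x-y^p\Psi$$
is a function on $E_0$, regular away from the origin. Since $\delta x=-x^{2p}\delta(1/x)$, its degree is at most $4p$. For non-zero $P\in H$ with reduction $\overline P$ we have $\delta(x(P))=R(\overline P)$. Moreover
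\begin{equation}\label{dR}
dR=y^p\eta-x^{p-1}dx,\qquad \cC\eta=dx/y.
\end{equation}

If $h\neq 0$ is divisible by $p$ then $r(h)=0$. Fix $h_0\in k^\times$, and let $Y$ be the curve with function field $k(x,y_1,y_2)$, where
$$y_1^2=f(x),\qquad y_2^2=f(x+h_0).$$
The two cubics are distinct, monic and separable. So $Y$ is geometrically connected of genus at most $4$, and $dx/y_1,dx/y_2$ are linearly independent over $k$. Let $R_i,\eta_i$ be the pull-backs of $R,\eta$ by the maps $(x,y_1)$ and $(x+h_0,y_2)$ from $Y$ to $E_0$. Let $B(x,z)$ be the integral polynomial $(x^p+z^p-(x+z)^p)/p$, and set
$$F=R_2-R_1-B(x,h_0).$$
Then $\deg F\ll p$, and (\ref{dR}) gives $dF=y_2^p\eta_2-y_1^p\eta_1$.

Let $h$ be a lift of $h_0$. Since $\delta(x+h)=\delta x+\delta h+B(x,h_0)$, each element counted by $r(h)$ gives a point of $Y(k)$ at which $F=\delta h$. Distinct elements give distinct points, and $h\mapsto\delta h$ is injective on the lifts of $h_0$. By assertion 2) of Corollary \ref{prim}, for any set $U$ of such lifts,
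$$\sum_{h\in U}r(h)\ll(p\,\#U)^{2/3}.$$
This contains assertion 1).

For assertion 2) we follow \cite{hbk}. Let $r_1\geq r_2\geq\cdots$ be the values of $r$ on the lifts of $h_0$. Then $r_i\ll p^{2/3}i^{-1/3}$ and $\sum r_i\leq p$, so
$$\sum_ir_i^2\ll\sum_{i\leq\sqrt p}p^{4/3}i^{-2/3}+p^{1/2}\sum_{i>\sqrt p}r_i\ll p^{3/2}.$$
Summing over $h_0$ and adding $r(0)^2\leq p^2$ gives $\sum_hr(h)^2\ll p^{5/2}$.
\end{proof}

\begin{corollary}\label{heil}
Any $N\leq p^2$ consecutive residues modulo $p^2$ include $O(N^{1/2}p^{1/3})$ elements of $\cX$. The elliptic Heilbronn sums $S(c)=\sum_{x\in\cX}e^{2\pi icx/p^2}$ satisfy
$$\sum_{c\bmod p^2}|S(c)|^4\ll p^{9/2}.$$
\end{corollary}

\begin{proof}
By assertion 1) of Theorem \ref{ell}, the interval contains $O(Np^{2/3})$ pairs of elements of $\cX$. The fourth moment is $p^2$ times the number of solutions in assertion 2).
\end{proof}

\begin{remark}
Exponential sums over lifts of points were studied by Voloch and Walker \cite{vw} and by Blache \cite{blache}. Their bounds involve a degree of size $p$, and are meant for large extensions of $\F_p$. For the multiplicative group a fourth moment bound implies a bound for each sum, because the sums are constant on the cosets of a large subgroup. That symmetry is absent here, and we do not obtain a non-trivial bound for an individual $S(c)$.
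\end{remark}

\section{The modular curve}

Let $\cJ\subset\Z/p^2\Z$ be the set of $j$-invariants of the canonical lifts of ordinary elliptic curves over $k$ with $j\neq 0,1728$. Reduction modulo $p$ is injective on $\cJ$. Let $\Phi_N$ be the classical modular polynomial, with $\Phi_1=x_1-x_2$. Call a polynomial in $x_1,x_2$ over a field {\it $d$-admissible} if it is absolutely irreducible of degree at most $d$, involves both variables, and divides no $\Phi_N$ with $N\leq d$.

\begin{theorem}\label{mod}
Let $G\in\Z_p[x_1,x_2]$ have degree at most $d$ and $d$-admissible reduction. Then
$$\#\{(j_1,j_2)\in\cJ^2;\ G(j_1,j_2)\equiv 0\bmod p^2\}\ll_d p^{5/6}.$$
\end{theorem}

In the rest of this section implied constants depend only on $d$, and we may assume that $p$ is large in terms of $d$. We begin by constructing a system.

We use Deligne's description of the canonical Frobenius lift on the ordinary locus; see \cite[\S7]{dwork}, \cite{koike}, and also \cite{finotti}. There is a function $R\in k(x)$, the sum of a polynomial of degree less than $p$ and of simple polar parts at supersingular values, such that
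$$\frac{j(q^p)-j(q)^p}{p}\equiv R(j(q))\bmod p.$$
Canonical lifts of curves over $k$ are fixed by this Frobenius lift, so $\delta j=R(j\bmod p)$ for $j\in\cJ$.

Write a prime for $d/dx$, and put $\Xi=x^{p-1}+R'$. Applying $\theta=q\,d/dq$ to the congruence gives $\Xi(j)=(\theta j)^{p-1}$ in $k((q))$. Now $\theta j=-jE_6/E_4$ and $E_{p-1}\equiv 1$. Writing the modular function $(\theta j)^{p-1}/E_{p-1}^2$ in terms of $j$, we see that $\Xi$ has no finite zeros other than $0$ and $1728$. Classically, $(\theta j)^{1/2}$, viewed as a function of $x=j$, solves
\begin{equation}\label{schwarz}
y''+Iy=0,\qquad I=\frac{x^2-1968x+2654208}{4x^2(x-1728)^2}.
\end{equation}
Its logarithmic derivative reduces modulo $p$ to $z=-\Xi'/(2\Xi)$. Hence $z'+z^2+I=0$. Setting
$$\cB=\begin{pmatrix}0&1\\-I&0\end{pmatrix},\qquad v=\begin{pmatrix}1\\z\end{pmatrix},\qquad w=\begin{pmatrix}0\\\Xi\end{pmatrix},$$
we obtain
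\begin{equation}\label{vw}
v'-\cB v=-zv,\qquad w'-\cB w=-zw-\Xi v.
\end{equation}

Let $Y$ be the smooth projective model of the plane curve $G=0$ over $k$. Both $x_1$ and $x_2$ are separating; we take $t=x_1$ and use the notation of section 2. The partial derivatives $G_1,G_2$ of $G$ are non-zero in $L$. On $R,\Xi,z,v,w,\cB$ a subscript $i$ will mean evaluation at $x_i$. Let $B$ be the reduction of $(G(x_1^p,x_2^p)-G^p)/p$, and put
$$F=G_1^pR_1+G_2^pR_2+B\in L.$$
For $j_1,j_2\in\Z/p^2\Z$, substituting $j_i=j_i^p+p\,\delta j_i$ gives
$$\delta(G(j_1,j_2))=G_1^p\,\delta j_1+G_2^p\,\delta j_2+B.$$
So, apart from $O(1)$ pairs with singular reduction, the pairs counted in Theorem \ref{mod} give distinct zeros of $F$ in $Y(k)$. Also
$$dF=G_1^p\,\Xi_1\,dx_1+G_2^p\,\Xi_2\,dx_2.$$

Define a vector in $L^2\otimes L^2=L^4$ and a matrix by
\begin{align*}
s&=F\,v_1\otimes v_2+G_1^p\,w_1\otimes v_2+G_2^p\,v_1\otimes w_2,\\
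\cA&=(\partial x_1)\,\cB_1\otimes 1+(\partial x_2)\,1\otimes\cB_2.
\end{align*}
By (\ref{vw}) and the formula for $dF$, equation (\ref{system}) holds with $\gamma=-z_1\partial x_1-z_2\partial x_2$. This system has $m=3$ and complexity $O(1)$. Viewed as a $2\times 2$ matrix, $s$ has upper left entry $F$, and
\begin{equation}\label{det}
\det s=-(G_1G_2)^p\,\Xi_1\Xi_2\neq 0.
\end{equation}

Let $\fg=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, acting on the tensor product. On $\fg(M)$ consider the operator $\nabla a=\partial a-[\cA,a]$.

\begin{lemma}\label{four}
There is $\epsilon_0\in(0,1)$, depending only on $d$, such that for large $p$ the only $\nabla$-stable $M$-subspaces $\fs\subset\fg(M)$ with $h(\fs)\leq\epsilon_0p$ are $0$, the two factors, and $\fg(M)$.
\end{lemma}

\begin{proof}
We extend the constants to $\overline K$, and first show that $h(\fs)\ll 1$. Extend the rank two system attached to (\ref{schwarz}) to a bundle $\mathcal V$ on $\mathbb P^1$, using the coordinates $(y,(x-c)y')$ near $c=0,1728$ and $(y,xy')$ near $\infty$. The connection has logarithmic poles. The differences of the eigenvalues of its residues at $0,1728,\infty$ are $\pm\frac13,\pm\frac12,0$.

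The bundle $x_1^*\mathfrak{sl}(\mathcal V)\oplus x_2^*\mathfrak{sl}(\mathcal V)$ thus carries a logarithmic connection, generically given by $\nabla$, with $O(1)$ poles. The eigenvalues of its residues have the form $n/6$ with $n$ an integer, $n\ll 1$. Let $\mathcal S$ be the subbundle with generic fiber $\fs$. Then $\deg\mathcal S=-h(\fs)+O(1)$. The residue formula for $\det\mathcal S$ shows that $6\deg\mathcal S$ is congruent modulo $p$ to an integer of size $O(1)$. For small $\epsilon_0$ and large $p$ it must equal that integer. So $h(\fs)\ll 1$.

Consequently $\fs$ has a basis whose coordinates have bounded degree. A function $f$ of bounded degree is a polynomial in $x_2$, of degree less than $d$, whose coefficients are rational functions of $x_1$ of bounded degree. (Solve for the coefficients in terms of the traces of the $fx_2^i$.) The existence of a $d$-admissible polynomial, together with a stable subspace of this bounded height other than the four listed, is therefore a first order statement about an algebraically closed field. If it held in infinitely many characteristics it would hold over $\mathbb C$. We show that it does not.

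Over $\mathbb C$, the equation (\ref{schwarz}) has projective monodromy $PSL_2(\Z)$. Pulling back by $x_1,x_2$ gives two homomorphisms $\rho_1,\rho_2$ from the fundamental group of a Zariski open subset of $Y$ to $PSL_2(\Z)$, with images of finite index. If there is a fifth stable subspace, the image of $(\rho_1,\rho_2)$ is not Zariski dense in $PGL_2^2$. By Goursat's lemma its closure is the graph of an automorphism of $PGL_2$, necessarily defined over $\Q$.

After a finite base change we thus have two elliptic schemes, with invariants $x_1$ and $x_2$, whose rational local systems $H^1$ are isomorphic and absolutely irreducible. The homomorphisms between these local systems form a one-dimensional space. By the theorem of the fixed part \cite[\S4.1]{deligne} it is a Hodge substructure, hence of type $(0,0)$. So the two elliptic schemes are isogenous, and $G$ divides some $\Phi_N$. Since $\Phi_N$ is irreducible of degree at least $N$, we get $N\leq d$. This contradicts admissibility.
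\end{proof}

The next proof uses Katz's observation \cite{katz} that the $p$-curvature preserves every subconnection of a tensor construction.

\begin{lemma}\label{free}
For large $p$ the system $(\cA,s)$ is $(\epsilon_0/12)$-free.
\end{lemma}

\begin{proof}
For a matrix $a$ over $M$ put $\cD_a=\sum a_{ij}T_j\,\partial/\partial T_i$. Then $[\cD,\cD_a]=\cD_{\nabla a}$ for $a\in\fg(M)$. Since $\partial^p=0$, we have $\cD^p=-\cD_\psi$, where
$$\psi=(\partial-\cA)^p=\psi_1\otimes 1+1\otimes\psi_2,\qquad \psi_i=\big(\partial-(\partial x_i)\cB_i\big)^p.$$
Adjoin $y_i=\Xi_i^{-1/2}$. By (\ref{vw}),
$$\psi_i(y_iv_i)=0,\qquad \psi_i(y_iw_i)=-\partial^{p-1}(\Xi_i\,\partial x_i)\,y_iv_i.$$
The form $\Xi_i\,dx_i=x_i^{p-1}dx_i+dR_i$ is not exact, so the last coefficient is non-zero. Thus $\psi_1$ and $\psi_2$ are nilpotent and non-zero. In particular $\psi$ lies in $\fg(M)$ but in neither factor.

Let $1\leq C<p$ and let $W\subset M[T]_C$ be non-zero and $\cD$-stable, with $h(W)\leq\epsilon_0p/12$. The space
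$$\fs=\{a\in\fg(M);\ \cD_aW\subset W\}$$
is $\nabla$-stable and contains $\psi$. An element $a$ lies in $\fs$ exactly when $\cD_a$ sends the Pl\"ucker vector of $W$ to a multiple of itself. So $\fs$ is defined by at most six independent linear equations, whose coefficients are quadratic forms over $k$ in that vector. Hence $h(\fs)\leq 12h(W)$, and $\fs=\fg(M)$ by Lemma \ref{four}.

Let $\overline W\subset L[T]_C$ be the image of $W\cap\cO_\xi[T]$. It is non-zero, and stable under the $\cD_a$ with $a\in\fg(k)$ and under the Euler vector field. By (\ref{det}) these vector fields span the tangent space of $L^4$ at $s$. Choose a non-zero $Q\in\overline W$ with the least multiplicity $\mu$ at $s$. If $\mu\geq 1$ then, as $\mu\leq C<p$, one of these vector fields sends $Q$ to a form of multiplicity exactly $\mu-1$. This contradicts the choice of $Q$. So $Q(s)\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mod}]
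Discard the $O(1)$ pairs at whose reduction $G_1G_2$ vanishes. Let $P\in Y(k)$ be the reduction of one of the remaining pairs. At $P$ the $R_i$ are regular and the $\Xi_i$ are units. So $s$ is regular at $P$, it is non-zero there by (\ref{det}), and its coordinate $F$ vanishes. Label this coordinate $T_1$. By Lemma \ref{free} we may apply Theorem \ref{stepanov} with $m=3$, $e=1$, $U=\{0\}$ and $C_0=p^{1/6}$. It bounds the number of such $P$ by $O(p^{5/6})$.
\end{proof}

\begin{corollary}
Every non-zero $h\in\Z/p^2\Z$ has $O(p^{5/6})$ representations as a difference of two elements of $\cJ$. The equation $j_1+j_2=j_3+j_4$ has $O(p^{17/6})$ solutions in $\cJ$.
\end{corollary}

\begin{proof}
If $p$ divides $h$ there are no representations. Otherwise $x_2-x_1-h$ has $1$-admissible reduction, and Theorem \ref{mod} applies. The second assertion follows from the first.
\end{proof}

\end{document}
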